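\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\newcommand{\M}{\mathcal{M}}
\newcommand{\bM}{\overline{\mathcal{M}}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Dop}{\mathcal{D}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sE}{\mathsf{E}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\title{Ricci flow through singularities near rotationally invariant metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In every dimension at least four, we show that a smooth metric which is $C^0$-close to a closed rotationally invariant metric generates a unique Ricci flow through singularities. This flow is a limit of Ricci flows with surgery and becomes extinct in finite time. The initial metric need not have any symmetry or satisfy any curvature condition. On the sphere, the required closeness depends only on the dimension and on a scale-invariant lower bound for the scalar curvature of the symmetric metric. We also show that, on any closed manifold, the metrics which flow through spherical and neck singularities form a $C^0$-open set.
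\end{abstract}

\tableofcontents

\section{Introduction}

A Ricci flow on a closed manifold often becomes singular in finite time, and many applications depend on continuing it afterwards. In dimension three this is always possible. Perelman constructed a flow with surgery \cite{P1,P2}, Kleiner and Lott obtained a \emph{singular Ricci flow} by sending the surgery scale to zero \cite{KL17}, and Bamler and Kleiner proved that this limit is determined by the initial metric \cite{BK}.

In higher dimensions, existence is known for special classes of initial data. One is the class of metrics with positive isotropic curvature; see \cite{Ha,CZ1,Br} and the recent preprint \cite{BT}. Another was found by Buttsworth, Hallgren and Zhang \cite{BHZ}. They proved that every $O(n+1)$-invariant metric on $\Sp^{n+1}$ or $\Sp^1\times\Sp^n$ generates flows with surgery and a singular Ricci flow, which has canonical neighborhoods and becomes extinct. Their pinching and noncollapsing estimates use the exact symmetry. Haslhofer \cite{Has} extended the uniqueness and stability theory to all dimensions. His theorem compares two flows which are already known to exist, so it does not provide a flow for nearby initial data.

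Individual singularities have been studied with less symmetry. The neckpinches of Angenent and Knopf \cite{AK} have analogues with a smaller isometry group \cite{IKS}. Carson \cite{Ca} constructed flows out of certain singular metrics close to warped products, extending \cite{ACK}. Bamler and Lai \cite{BL} have developed a local theory of almost cylindrical regions with no symmetry assumption. For mean curvature flow, the stability of neckpinches was studied by Schulze and Sesum \cite{SS}.

In this paper we follow non-symmetric metrics through all of their singularities. Our first result extends the existence theorem of \cite{BHZ} to a bi-Lipschitz neighborhood of definite size. Definitions are given in Section 2. The singular Ricci flows in this paper have simply connected canonical neighborhood models.

\begin{thm}[Existence without symmetry]\label{main}
For every $n\ge3$ and $D\ge0$ there are $\eta,\kappa>0$ with the following property. Let $\bar g$ be a rotationally invariant metric on $\Sp^{n+1}$, scaled so that its largest orbit has radius $1$, and suppose $R_{\bar g}\ge-D$. Then every smooth metric $g$ with
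\[
|g-\bar g|_{\bar g}\le\eta
\]
generates a unique singular Ricci flow. This flow is a limit of Ricci flows with surgery starting at $g$, it is $\kappa$-noncollapsed below the scale $\sqrt t$, and it is extinct by time $\frac1{n-1}$. For every $\epsilon>0$ there is $K=K(n,D,\epsilon)$ such that all points with $t|\Rm|\ge K$ are $\epsilon$-canonical.
\end{thm}

Every rotationally invariant metric on the sphere satisfies the hypothesis for some $D$. The constant $\eta$ does not depend on an upper curvature bound, on the diameter, or on the number and radii of the necks of $\bar g$. If $R_{\bar g}\ge0$, it depends only on $n$. The curvature of $g$ is unrestricted. We do not know whether $\eta$ can be chosen independently of $D$.

The proof is a continuity argument along the segment from $\bar g$ to $g$. Its openness part holds on every closed manifold.

\begin{thm}[Openness]\label{open}
Let $M^{n+1}$ be closed, $n\ge3$, and let $0<T<\infty$. The smooth metrics which generate a singular Ricci flow on $[0,T]$ form a $C^0$-open set, and each of these flows is a limit of Ricci flows with surgery. The metrics which generate a singular Ricci flow that becomes extinct also form a $C^0$-open set.
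\end{thm}

In particular, the rotationally invariant metrics on $\Sp^1\times\Sp^n$ also have a neighborhood in which the flow exists until extinction.

To prove Theorem \ref{open}, we show that canonical neighborhoods of a fixed quality imply a Hamilton--Ivey estimate. As a result their quality improves at much smaller scales. On the remaining bounded range of scales it is recovered from the stability theorem of \cite{BK,Has}. The constants in that theorem degenerate with the geometry of the initial metric, so Theorem \ref{main} needs a further ingredient. This is a scale-invariant bound for solutions of the linearized flow in terms of the supremum of their initial data.

The main new steps are the following:
\begin{itemize}
\item a local Hamilton--Ivey estimate in every dimension, which is preserved by surgery;
\item a surgery construction which needs no global curvature condition;
\item a barrier for the Lichnerowicz heat equation on flows close to a rotationally invariant one, valid through all singular times;
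\item a construction of comparison maps by integrating along a path of initial metrics.
\end{itemize}
The blow-up arguments follow Perelman. The conformal interpolation in the surgery is Hamilton's \cite{Ha}, and we perform surgery before the singular time as in \cite{B3MP}. The barrier is built on the Anderson--Chow inequality \cite{AC,CW}; barriers for perturbations of warped products were used earlier in \cite{Ca}. The treatment of rough data follows Koch and Lamm \cite{KoL}.

\section{Preliminaries and notation}

\subsection{Conventions}

Throughout, $n\ge3$, $m=n+1$ and $\Box=\partial_t-\Delta$. The letters $c,C$ denote positive constants which may change from line to line. After Uhlenbeck's trick, $\Box\Rm=Q(\Rm)$, where
\begin{equation}\label{Q}
Q(S)_{ijkl}=S_{ijpq}S_{klpq}+2S_{ipkq}S_{jplq}-2S_{iplq}S_{jpkq}
\end{equation}
and $S_{ijij}$ is a sectional curvature. For a unit vector $v$, set
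\[
\sI=\tfrac12g\owedge g,\qquad \sE_v=(v\otimes v)\owedge g,\qquad \sC_v=\sI-\sE_v .
\]
Thus $\sC_v$ is the curvature tensor of the cylinder with axis $v$. We regard curvature tensors as operators on two-forms, with $\sI$ the identity. Recall that $S\ge0$ implies $Q(S)\ge0$, and that
\begin{equation}\label{shift}
Q(S+r\sI)=Q(S)+2r\Ric_S\owedge g+2nr^2\sI .
\end{equation}

A rotationally invariant metric has the form $ds^2+\psi^2g_{\Sp^n}$, where $g_{\Sp^n}$ has curvature $1$. Its curvature tensor is $\mu\sC_v+\lambda\sE_v$, with
\[
v=\partial_s,\qquad \lambda=-\frac{\psi_{ss}}\psi,\qquad \mu=\frac{1-\psi_s^2}{\psi^2}.
\]
Along the Ricci flow we have
\begin{equation}\label{sym}
\mu_s=2\frac{\psi_s}{\psi}(\lambda-\mu),\qquad \Box\psi^2=-2(n-1)-4\psi_s^2 .
\end{equation}

\subsection{Models and canonical neighborhoods}

A \emph{$\kappa$-solution} is a complete nonflat ancient flow with bounded nonnegative curvature operator which is $\kappa$-noncollapsed at all scales. A \emph{model} is the shrinking sphere $\Sp^{m}$, the shrinking cylinder $\mathbb R\times\Sp^n$, the Bryant soliton, or Perelman's ancient solution on $\Sp^m$. We use two known facts.
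\begin{itemize}
\item The models are the rotationally invariant $\kappa$-solutions. The set $\mathcal K$ of their pointed time slices, normalized by $R=1$ at the base point, is compact under smooth equivariant convergence. See \cite{LZ,BDNS} and \cite[Section 3.3]{BHZ}.
\item A simply connected $\kappa$-solution with uniformly positive isotropic curvature is a model \cite{BN,BDNS}.
\end{itemize}
All models other than the cylinder have positive curvature.

\begin{lem}\label{lammu}
Every model satisfies $0\le\lambda\le\mu$. In particular, $R\psi^2\le n(n+1)$.
\end{lem}
\begin{proof}
The scale-invariant function $a=\psi^2(\mu-\lambda)$ satisfies \cite{AK}
\[
a_t=a_{ss}+(n-4)\frac{\psi_s}\psi a_s-4(n-1)\frac{\psi_s^2}{\psi^2}a .
\]
It attains its minimum on $\mathcal K$. If the minimum were negative, the strong maximum principle would make $a$ a negative constant on some model. But $a=0$ at a pole and $a=1$ on the cylinder.
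\end{proof}

\begin{defin}
A point $x$ is \emph{$\epsilon$-canonical} if $R(x)>0$ and there are $(N,g_N,o)\in\mathcal K$ and an embedding $\Psi$ of $B(o,\epsilon^{-1})$ into the time slice of $x$ such that $\Psi(o)=x$ and $\|R(x)\Psi^*g-g_N\|_{C^{[1/\epsilon]}}<\epsilon$. A flow is \emph{$(\epsilon,K)$-controlled}, where $K\ge1$, if all points with $t|\Rm|\ge K$ are $\epsilon$-canonical.
\end{defin}

A \emph{$\delta$-neck} with center $x$ and scale $R(x)^{-1/2}$ is defined in the same way, using the piece $(-\delta^{-1},\delta^{-1})\times\Sp^n$ of the cylinder. Fix a small $\delta_0=\delta_0(n)$, as required by the comparison geometry quoted in Section 3.2.

\begin{lem}\label{basic}
There are $C$ and $\epsilon_0$, depending on $n$, such that the following hold at every $2\epsilon_0$-canonical point $x$ with $R(x)=1$.
\begin{enumerate}[(i)]
\item $|\nabla^i\Rm|(x)\le C$ for $i\le2$, and $\operatorname{Vol}B(x,r)\ge r^m/C$ for $r\le1$.
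\item If $x$ is the midpoint of a minimizing segment of length $C$, then $x$ is the center of a $\delta_0$-neck.
\item If the component of $x$ has diameter at least $C$, then $B(x,C)$ contains the center of a $\delta_0$-neck of scale at most $C$.
\item Every loop at $x$ of length at most $2\pi m$ is contractible in $B(x,C)$.
\end{enumerate}
Moreover, a $\kappa$-solution all of whose points are $2\epsilon_0$-canonical is a model.
\end{lem}
\begin{proof}
Counterexamples with $C\to\infty$ and $\epsilon_0\to0$ subconverge to a model. A model containing a line is the cylinder, a noncompact model contains $\delta_0/2$-necks, and every model is exhausted by compact simply connected sets. This proves (i)--(iv).

For the last claim, Lemma \ref{lammu} shows that the solution has uniformly positive isotropic curvature. Its universal cover is therefore a model. If the cover is the cylinder, the deck group has bounded orbits, since a compact quotient collapses as $t\to-\infty$. It then preserves a cross-section. In the other nonround cases it permutes the poles, and so again preserves an orbit. By Lemma \ref{lammu}, a nontrivial deck group would thus give a noncontractible loop of length at most $\pi mR^{-1/2}$. The same is true in the round case. This contradicts (iv).
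\end{proof}

We will decrease $\epsilon_0$ finitely many times, depending only on $n$. By (i), canonical points satisfy
\begin{equation}\label{deriv}
|\Rm|\le CR,\qquad |\nabla R^{-1/2}|+|\partial_tR^{-1}|\le C .
\end{equation}
We also use the following without comment: a limit of $\epsilon/2$-canonical points is $\epsilon$-canonical, and so are all points near it.

\subsection{Singular Ricci flows}

We use Ricci flow spacetimes $(\M,t,\partial_t,g)$ as in \cite{KL17}, and write $\M_t$ for the time slices.

\begin{defin}
A \emph{singular Ricci flow} on $[0,T]$ is a Ricci flow spacetime such that $\M_0$ is closed, $|\Rm|$ is a proper function, and for every $\epsilon>0$ all points of sufficiently large $|\Rm|$ are $\epsilon$-canonical. If $\M_T=\emptyset$, the flow is \emph{extinct}, and we continue it by empty slices.
\end{defin}

Such a flow is determined by its initial metric \cite{BK,Has}. Since $R$ is proper and bounded below, the minimum principle applies to $\Box R=2|\Ric|^2$. For example, if $Y\subset\M$ is open and disjoint from $\M_0$, then minimizing $R+\gamma t$ and letting $\gamma\searrow0$ gives
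\begin{equation}\label{minp}
\inf_YR\ge\inf_{\partial Y}R .
\end{equation}
In particular no component appears from nothing, and $\M$ agrees with the smooth Ricci flow as long as the latter exists. Similarly, lower bounds for $R$ are preserved, and if $R\ge R_0>0$ on a slice, then the flow is extinct after a further time $m/(2R_0)$.

If $\M$ is $(\epsilon_0,K)$-controlled, then by \eqref{deriv} each point with $t|\Rm|\le K'$ has a backward parabolic neighborhood of radius $c\sqrt t$ on which $t|\Rm|\le C$. Here $c,C$ depend only on $n,K,K'$. We apply Shi's estimates on these neighborhoods.

\begin{thm}[{\cite[Theorem 1.1, Proposition 2.4, Section 4.2]{BHZ}}]\label{bhz}
A closed rotationally invariant metric generates a rotationally invariant singular Ricci flow which becomes extinct. If $\ell=-\lambda_{\min}(\Rm)$ is positive at a point, then $R\ge2\ell(\log(t\ell)-C(n))$ there. If the initial manifold is $\Sp^{n+1}$, the flow is $\kappa_0(n)$-noncollapsed at all scales.
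\end{thm}

Part (a) of the next theorem is the strong stability theorem \cite[Theorem 1.7]{BK}, after a rescaling, and part (b) is \cite[Theorem 9.8]{BK}. Their extension to higher dimensions is due to Haslhofer. He shows in \cite[Section 2]{Has} that the proof in \cite{BK} works in every dimension, and records the quantitative form (a) in the remark following his Theorem 1.3.

\begin{thm}[Bamler--Kleiner, Haslhofer]\label{bk}
If $\epsilon_0(n)$ is small, the following hold.
\begin{enumerate}[(a)]
\item There is $E(n)$, and for every $q\ge1$ there is $C(n,q)$, with the following property for $0<r\le C^{-1}$. Let $\M,\M'$ be Ricci flow spacetimes on $[0,T]$, where $q^{-1}\le T\le q$. Suppose their initial metrics lie on the same closed manifold, both satisfy $|\Rm|\le q$, and $|g_0'-g_0|\le r^{2E}$. Suppose that in both spacetimes the set $\{|\Rm|\le Cr^{-2}\}$ is compact, and that its points with $|\Rm|\ge q$ are $\epsilon_0$-canonical. Then there is a time-preserving embedding $\phi$ of $\{|\Rm|<C^{-1}r^{-2}\}\subset\M$ into $\M'$, equal to the identity at $t=0$, whose inverse solves the harmonic map heat flow, and
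\[
|\phi^*g'-g|\le Cr^{2E}(1+|\Rm|)^E .
\]
\item Let $h$ solve the Lichnerowicz heat equation $\partial_th=\Delta_Lh$ on a model for $t\le0$. If $|h|\le CR^{e}$ for some $e>1$, then $h=0$.
\end{enumerate}
\end{thm}

In (a), $h=\phi^*g'-g$ solves the Ricci--DeTurck equation. This is strictly parabolic, and its linearization is the Lichnerowicz heat equation. Up to sign, $\phi^*\partial_t-\partial_t$ is the DeTurck vector field, which is bounded by $C|\nabla h|$ where $h$ is small.

\subsection{The surgery procedure}

We use caps which are everywhere close to a model. Write the Bryant soliton as $ds^2+\psi^2g_{\Sp^n}$, with $s$ increasing toward the tip. Place $s=0$ at a distant orbit and scale so that $R=1$ there. Let $\chi$ be smooth and nondecreasing, with $\chi=0$ for $s\le0$, $\chi=e^{-1/s}$ for small $s>0$, and $\chi=1$ for $s\ge1$. Define $\tilde\psi$ by $\tilde\psi'=\chi\psi'$ and $\tilde\psi=\psi$ for $s\ge1$. Then $\tilde\psi''=\chi'\psi'+\chi\psi''<0$ for $s>0$. Rescale so that the cylindrical end has $R=1$.

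As the chosen orbit recedes, these metrics, based at $s=0$, converge smoothly to the cylinder. So for each $\alpha\in(0,\epsilon_0/4]$ we obtain a metric $g_\alpha$ on $\mathbb R^m$ such that all points are $\alpha$-canonical, $R\ge3/4$, and $0<\lambda\le\mu$ for $s>0$. In a conformal coordinate $z$ vanishing at $s=0$, we have $g_\alpha=e^{-2\varphi(z)}g_{\rm cyl}$, where $\varphi=0$ for $z\le0$. By the choice of $\chi$,
\begin{equation}\label{flat}
\varphi''>0\ \text{ for } z>0,\qquad \varphi,\varphi'=o(\varphi'')\ \text{ as }z\searrow0 .
\end{equation}

Let $\delta=\delta(\alpha)$ be small. An \emph{$(\alpha,\varrho)$-surgery} removes the middle half of a $\delta$-neck of scale $\varrho$ and attaches two caps. At each boundary sphere, write the rescaled neck metric as $g_{\rm cyl}+k$, with $z=0$ on the sphere and $z$ increasing into the removed part. The rescaled cap metric is $e^{-2\varphi}(g_{\rm cyl}+\zeta k)$, continued by $g_\alpha$. Here $\zeta$ is a fixed cutoff, equal to $1$ for $z\le1$ and to $0$ for $z\ge2$. We call the points of the caps \emph{new}.

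A \emph{flow with $(\alpha,\varrho)$-surgery} is a finite sequence of smooth closed Ricci flows on consecutive compact time intervals, which may have length zero. Each arises from the preceding one by such a surgery or by discarding components. From now on a \emph{flow} is either a flow with surgery or a singular Ricci flow. Inequality \eqref{minp} holds for flows with surgery if the new points are counted as part of $\partial Y$.

\begin{lem}\label{surg}
If $\delta(\alpha)$ is small, then the following hold.
\begin{enumerate}[(i)]
\item Each cap has diameter at most $C_\alpha\varrho$ and satisfies $\frac12\le\varrho^2R\le C_\alpha$. At its tip, $\varrho^2\Ric\ge\frac1{2m}$.
\item Each surgery decreases the volume by at least $\varrho^m$.
\item New points are $2\alpha$-canonical. If $2\alpha\le\epsilon\le\epsilon_0$, every surviving $\epsilon$-canonical point remains $\epsilon$-canonical.
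\end{enumerate}
\end{lem}
\begin{proof}
As $\delta\to0$, the rescaled region around a cap converges smoothly to $g_\alpha$, and the rescaled volume removed tends to infinity. This proves everything except the last sentence. If the canonical neighborhood of $x$ misses the removed part, it is unchanged. Otherwise the compactness of $\mathcal K$ gives $R(x)\ge c_\alpha\varrho^{-2}$. Then $x$ lies within distance $C_\alpha\varrho$ of a cap, and so is $2\alpha$-canonical after the surgery.
\end{proof}

\section{Regions of high curvature}

\subsection{A local Hamilton--Ivey estimate}

For a unit vector $v$, let $\mathcal Y_v$ be the space of tensors $(v\otimes w+w\otimes v)\owedge g$ with $w\perp v$. Let $\mathcal Z_v$ be the orthogonal complement of $\sC_v$, $\sE_v$ and $\mathcal Y_v$ in the space of curvature tensors, and let $\pi_v$ be the projection onto it. For dimensional constants $a$ (small) and $a'$ (large), put
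\[
\ell(S)=-\lambda_{\min}(S),\qquad f(S)=\max_{|v|=1}\big(-\Ric_S(v,v)+a|\pi_vS|\big),
\]
\[
p=\max\{\ell,f\},\qquad F=R-a'f .
\]
These functions are homogeneous of degree one. The first three are convex and $F$ is concave.

If $e=\cos\theta\,v+\sin\theta\,w$ with $w\perp v$, then $\Ric_{\sC_e}(v,v)=(n-1)\sin^2\theta$ and $\pi_v\sC_e=-\sin^2\theta\,\pi_v\sE_w$. So for small $a$ we have $f(\sC_e)=0$, and the maximum is attained only at $v=\pm e$. Consequently
\begin{equation}\label{onmodel}
\ell=-\lambda,\qquad f=-n\lambda\qquad\text{for } S=\mu\sC_e+\lambda\sE_e,\quad 0\le\lambda\le\mu .
\end{equation}

\begin{lem}\label{ode}
The constants $a,a',\epsilon_0$ can be chosen so that the curvature tensor $S$ of any $\epsilon_0$-canonical point satisfies $R/2\le F\le CR$ and has the following property. If $p(S)>0$, there are linear functionals $\hat p\le p$ and $\hat F\ge F$, with equality at $S$, and a number $H\le CF$, such that
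\[
\hat p(Q(S))\le Hp-cp^2,\qquad \hat F(Q(S))\ge HF .
\]
\end{lem}
\begin{proof}
Once $a$ and $a'$ are fixed, the bounds for $F$ follow from \eqref{onmodel} if $\epsilon_0$ is small. Suppose $p(S)>0$. By \eqref{onmodel}, a multiple of $S$ is as close as we wish to some $\sC_e$. Let $v$ attain the maximum defining $f(S)$, so that $v$ is close to $\pm e$. After scaling,
\[
S=\sC_v+\lambda\sE_v+Y+Z,\qquad Y\in\mathcal Y_v,\quad Z\in\mathcal Z_v,\qquad f=-n\lambda+a|Z|,
\]
where $\lambda,Y,Z$ are small.

Rotate $S$ in a plane containing $v$. For a suitable plane, $\Ric(v,v)$ changes at a rate of at least $c|Y|$. The derivatives of $\sC_v$ and $\sE_v$ lie in $\mathcal Y_v$, so $\pi_vS$ changes at a rate of at most $C(|Y|+|Z|)$. The maximality of $v$ gives $|Y|\le Ca(|Y|+|Z|)$. Fix $a$ so that this implies $|Y|\le|Z|$.

Next we compute the derivative $dQ$ at $\sC_v$ from \eqref{Q}. Let the index $0$ stand for $v$, and let $i,j,k,l$ be orthogonal to $v$. For a curvature tensor $U$, let $U^\perp$ be its restriction to $v^\perp$ and put $A_{ij}=U_{0i0j}$. Using the Bianchi identity, we find
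\begin{align*}
dQ(U)^\perp&=2\Ric_{U^\perp}\owedge g^\perp,\\
dQ(U)_{0i0j}&=2(\operatorname{tr}A\,\delta_{ij}-A_{ij}),\\
dQ(U)_{0jkl}&=2\big(\delta_{jl}(\Ric_U)_{0k}-\delta_{jk}(\Ric_U)_{0l}\big).
\end{align*}
So $dQ$ preserves $\mathcal Y_v$ and $\mathcal Z_v$. On $\mathcal Z_v$ it is symmetric, with eigenvalues among $2(n-2)$, $0$ and $-2$. Let $N=Z/|Z|$, or $N=0$ if $Z=0$. Since $Q(\sC_v+\lambda\sE_v)$ is orthogonal to $\mathcal Z_v$, we get
\[
\langle N,Q(S)\rangle\le2(n-2)|Z|+C(|\lambda|+|Z|)|Z| .
\]
Every $O(n)$-invariant linear functional vanishes on $\mathcal Y_v\oplus\mathcal Z_v$. Hence
\[
\Ric_{Q(S)}(v,v)=2n\lambda(\lambda+n-1)+O(|Z|^2),\qquad H_0:=\frac{2|\Ric_S|^2}R=2(n-1)+O(\lambda^2+|Z|^2).
\]
The functional $\hat f=-\Ric(v,v)+a\langle N,\cdot\rangle$ supports $f$ at $S$. For small $\epsilon_0$, the last two displays give
\begin{equation}\label{fode}
\hat f(Q(S))\le H_0f-\lambda^2-a|Z|\le H_0f-cf^2 .
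\end{equation}

Suppose now that $\ell>0$. As in \cite{BCW}, consider $U=S+\ell\sI\ge0$, and let $\omega$ be a unit two-form in its kernel. Since $|\lambda+\ell|\le C|Z|$, we have $U=(1+\ell)\sC_v+O(|Z|)$. Therefore $\omega=v\wedge w+O(|Z|)$ for a unit vector $w\perp v$, and
\[
(\Ric_U\owedge g)(\omega,\omega)=(n-1)(1+\ell)+O(|Z|).
\]
Let $\hat\ell(S')=-S'(\omega,\omega)$. By \eqref{shift} and $Q(U)\ge0$,
\begin{equation}\label{lode}
\hat\ell(Q(S))\le2(n-1)\ell-2\ell^2+C\ell|Z|\le(H_0+C_1|Z|)\ell-\ell^2,
\end{equation}
where $C_1=C_1(n)$.

Take $H=H_0+C_1|Z|$. The inequality for $p$ follows from \eqref{fode} and \eqref{lode}. With $\hat F=R-a'\hat f$, \eqref{fode} gives $\hat F(Q(S))\ge H_0F+aa'|Z|$. Fix $a'=2n^2C_1/a$. For small $\epsilon_0$ we have $F\le2n^2$, and so $\hat F(Q(S))\ge HF$.
\end{proof}

\begin{prop}\label{pinch}
There are dimensional constants $B,B_0$ such that, if $\delta(\alpha)$ is small enough, every $(\epsilon_0,K)$-controlled flow satisfies
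\[
p\le\Pi(F,t):=\frac{BF}{\log\max\{tF/K,B_0\}}\qquad\text{wherever } t|\Rm|\ge K .
\]
\end{prop}
\begin{proof}
Choose $B_0\ge e^2$ so that $tF>B_0K$ implies $t|\Rm|>K$. Then $\Pi$ is increasing in $F$, and it is concave in $F$ where $tF>B_0K$. Fix $\theta>0$. We prove that $p<\theta F+\Pi$. For large $B$ this holds at every $\epsilon_0$-canonical point with $tF\le B_0K$. In a singular flow it also holds outside a compact set, by \eqref{onmodel}.

We first check that surgery preserves the inequality. Scale so that $\varrho=1$. By \eqref{flat} and the formula for a conformal change, the curvature tensor in an orthonormal frame changes by
\[
\varphi''\big(\sE_{\partial_z}+O(\delta)+o(1)\big)\qquad\text{as } z\searrow0 .
\]
Near the cylindrical tensor, the supporting functionals of $\ell$ and $f$ take values near $-1$ and $-n$ on $\sE_{\partial_z}$. So there is $z_0(\alpha)>0$ such that, on $0<z\le z_0$, the surgery decreases $\ell$ and $f$ and increases $R$. It therefore decreases $p$ and increases $F$ there. On the compact set $z\ge z_0$, the metric $g_\alpha$ has $p<0$ by \eqref{onmodel}, and so does the cap if $\delta$ is small.

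If the inequality fails, it thus fails first at a point which is not new and has $tF>B_0K$. At this point $p=\theta F+\Pi\ge\Pi>0$. Extend $\hat p$ and $\hat F$ by parallel transport, as in Hamilton's tensor maximum principle. Lemma \ref{ode} and the concavity of $\Pi$ give
\[
0\le H(\Pi-F\,\partial_F\Pi)-\partial_t\Pi-cp^2\le\Pi^2\Big(\frac H{BF}+\frac1{BtF}-c\Big).
\]
The right side is negative for large $B$, a contradiction. Now let $\theta\searrow0$.
\end{proof}

\subsection{Improvement of canonical neighborhoods}

\begin{prop}\label{blow}
\
\begin{enumerate}[(a)]
\item For every $\epsilon>0$ there are $L(\epsilon)$ and $\bar\alpha(\epsilon)>0$ with the following property. An $(\epsilon_0,K)$-controlled flow which is singular, or has surgeries with $\alpha\le\bar\alpha(\epsilon)$, is $(\epsilon,L(\epsilon)K)$-controlled.
\item For every $\alpha$ there is $\Theta(\alpha)\geq 2$ with the following property. Consider an $(\epsilon_0,K)$-controlled flow with $(\alpha,\varrho)$-surgery at a time $t\ge\Theta K\varrho^2$. If a component contains a point with $\varrho^2R\le\Theta^{-1}$ and a point with $\varrho^2R\ge\Theta$, then it contains a $\delta(\alpha)$-neck of scale $\varrho$.
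\item For every $\epsilon>0$ there is $K(n,\epsilon)$ such that every rotationally invariant singular Ricci flow starting on $\Sp^{n+1}$ is $(\epsilon,K)$-controlled.
\end{enumerate}
\end{prop}
\begin{proof}
We may assume $\epsilon\le\epsilon_0$. In each case we take a sequence of counterexamples and choose points $x_j$ at times $t_j$.

In (a), we have $\alpha_j\to0$ and $t_jR(x_j)/K_j\to\infty$, and $x_j$ is not $\epsilon$-canonical. In (b), we let $\Theta_j\to\infty$ and choose $x_j$ with $R(x_j)=\varrho_j^{-2}$ on a minimizing geodesic between the two given points. In (c), the supremum of $t|\Rm|$ over the points which are not $\epsilon$-canonical is finite for each flow and tends to infinity. We choose such a point $x_j$ at which half of the supremum is attained.

Restrict to $[t_j/2,t_j]$, rescale so that $R(x_j)=1$, and move $x_j$ to time $0$. The time intervals exhaust $(-\infty,0]$. All points with $|\Rm|\ge q_j$ are $\epsilon_0$-canonical, where $q_j\to0$ in (a) and (b), and $q_j\le C$ in (c). By Proposition \ref{pinch} or Theorem \ref{bhz}, $\ell\le o(1)(1+|\Rm|)$. So all limits below have $\Rm\ge0$. In (a) and (b) they also have $f\le0$.

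\medskip\noindent\textbf{Step 1: Bounded curvature at bounded distance.} We claim that if points $z_j$ lie at bounded times and $R(z_j)$ is bounded, then the curvature is bounded at bounded distance from $z_j$.

Suppose not. Minimizing geodesics toward points of diverging curvature then converge to a geodesic of finite length, in an incomplete limit, along which $R\to\infty$. By Lemma \ref{basic}(ii), its final part is covered by $\delta_0$-necks. The rescalings of such a nonnegatively curved horn subconverge to a piece of a nonflat metric cone. This step of Perelman's argument uses only comparison geometry in one time slice and does not depend on the dimension; see \cite[proof of Theorem 52.7, Step 2]{KL08}.

A diagonal argument gives points $z_j'$, with $R(z_j')\to\infty$ as slowly as we like, whose unit balls $B_j$ in the metrics $R(z'_j)g$ converge to an open piece of this cone. Suppose a subsequence of the $B_j$ can be followed backward for a definite rescaled time without meeting a new point. Then the piece of cone is the final slice of a local Ricci flow with $\Rm\ge0$. This contradicts Hamilton's strong maximum principle.

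So $B_j$ meets a new point after a rescaled time tending to zero. In case (b), Lemma \ref{surg}(i) shows that $\varrho_j^2R(z_j')$ is bounded above and below. But after passing to a subsequence we could have chosen $z_j'$ so that this quantity tends to $0$ or to $\infty$. In case (a) the new point is $2\alpha_j$-canonical, so the piece of cone embeds isometrically in a model. This is impossible. On the cone, $\Ric$ has a null direction and $\nabla R\ne0$, whereas the only model with a null direction is the cylinder.

\medskip\noindent\textbf{Step 2: Limits of time slices.} Let $x_j(t)$ be the worldline of $x_j$. Suppose that $t_j'$ and $R(x_j(t_j'))$ are bounded. Then the slices based at $x_j(t_j')$ subconverge to a complete manifold, at least in $C^{[1/(2\epsilon_0)]}$. In (a) and (b) this holds by Step 1, because \eqref{deriv} shows that all points at bounded distance are canonical. In (c) it follows from Step 1, Shi's estimates and Theorem \ref{bhz}.

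The limit has bounded curvature. Otherwise, by Lemma \ref{basic}(iii), it would contain $2\delta_0$-necks of arbitrarily small scale. This cannot happen in a complete manifold of nonnegative curvature \cite[Proposition 2.2]{CZ1}.

\medskip\noindent\textbf{Step 3: Proof of (b).} Here $\varrho_j=1$. By Step 1 and \eqref{deriv}, both ends of the geodesic go to infinity. So the limit at time $0$ splits off a line, with direction $v$. Since $f\le0$ and $\Ric(v,\cdot)=0$, its curvature tensor is a multiple of $\sC_v$ at every point. By Schur's lemma and Lemma \ref{basic}(iv), the limit is the round cylinder.

It remains to show that the convergence is smooth. By Shi's estimates, it suffices to show that no point of a cap created during $[-c_\alpha,0]$ survives to lie at bounded distance from $x_j$. For small $c_\alpha$, Lemmas \ref{basic}(i) and \ref{surg}(i) show that such a cap, while intact, has diameter at most $2C_\alpha$ and has $\Ric\ge\frac1{4m}$ at its tip. For small $\delta(\alpha)$ it cannot meet the middle half of a $\delta$-neck of scale $1$. So it stays intact unless its component is discarded. Its tip would therefore lie at bounded distance from $x_j$, contradicting the splitting. Thus $x_j$ is the center of a $\delta(\alpha)$-neck for large $j$.

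\medskip\noindent\textbf{Step 4: Extension backward in time in (a) and (c).} If there are surgeries, let $\beta_j=1/\log\log\alpha_j^{-1}$. Let $s_j\le0$ be the last surgery time at which $x_j(t)$ is $\beta_j$-canonical after the surgery. If there is no such time, let $s_j$ be the left end of the time interval. By Lemma \ref{surg}(iii), the worldline exists on $[s_j,0]$. We may assume $s_j\to s\in[-\infty,0]$.

At bounded times in $(s_j,0]$ at which $R(x_j(t))$ is bounded, no new point lies at bounded distance from $x_j(t)$. Indeed, by Step 1 and \eqref{deriv} such a point would have curvature comparable to $1$. As it is $2\alpha_j$-canonical, $x_j(t)$ would be $\beta_j$-canonical for large $j$.

Let $(-\tau,0]\subset(s,0]$ be the maximal interval on which a subsequence converges to a complete flow with curvature bounded on compact time intervals. Suppose $\tau<\infty$. If $\tau>0$, Hamilton's Harnack inequality gives $R\le C/(t+\tau)$. Let $d$ be the time-$t$ distance from the base point $x_\infty$. By \cite[Lemma 8.3]{P1}, $\Box d\ge-C(t+\tau)^{-1/2}$ in the barrier sense where $d\ge\sqrt\tau$. Take a smooth nondecreasing $\chi$ which vanishes on $[0,\sqrt\tau]$ and has slope $1$ near infinity. Then
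\[
\Box\big(R+\chi(d)\big)\ge-C-C(t+\tau)^{-1/2}.
\]
The right side is integrable in time. Hence the minimum of $R+\chi(d)$ on each slice is bounded uniformly on $(-\tau,0]$. Step 1 and a diagonal argument show that $R(x_\infty,t)$ is bounded.

We may now apply Step 2 at the times $\max\{s_j,-\tau\}$; this also covers $\tau=0$. By \eqref{deriv} and the absence of nearby surgeries, the limit extends with bounded curvature to $[-\tau-c,0]\cap[s,0]$. By maximality, $s=-\tau$. The slice at time $s$ is a model, since $\beta_j\to0$. Shi's estimates with initial derivative bounds give smooth convergence on $[s,0]$. By uniqueness of complete flows with bounded curvature \cite{CZ2}, the slice at time $0$ is a model.

If $\tau=\infty$, the limit is a $\kappa$-solution. In (a) all its points are $2\epsilon_0$-canonical, so it is a model by Lemma \ref{basic}. In (c) it is a nonflat limit of rotationally invariant flows. It is therefore rotationally invariant \cite[Section 3.2]{BHZ}, and so a model. In all cases $x_j$ is $\epsilon$-canonical for large $j$, a contradiction.
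\end{proof}

\section{Ricci flow through singularities}

\subsection{Convergence of spacetimes}

Call a sequence of flows $\M^j$ on $[0,T_j]$ \emph{admissible} if the following hold. The $T_j$ are bounded above and away from zero. The flows are $(\epsilon_0,K)$-controlled for a single $K$. Their initial metrics converge smoothly to a metric $g_0$. Finally, if there are surgeries, then $\alpha_j\to0$, and the infimum of $R$ over the removed and new points tends to infinity. Such flows are smooth, with uniformly bounded geometry, on a fixed interval $[0,t_0]$.

\begin{lem}\label{conv}
Let $\M^j$ be admissible.
\begin{enumerate}[(i)]
\item Suppose $g_0$ generates a singular Ricci flow $\M$ on an interval containing every $[0,T_j]$. Then there are embeddings $\phi_j$ as in Theorem \ref{bk}(a) such that $\phi_j^*g^j\to g$ and $\phi_j^*\partial_t\to\partial_t$ smoothly on compact subsets of $\M$, for $t\le T_j$. Points of $\M^j$ with bounded curvature lie in the image of a fixed compact set for large $j$.
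\item If $T_j=T$ and the volumes of the slices are uniformly bounded, then a subsequence converges to a singular Ricci flow on $[0,T]$ with initial metric $g_0$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) Delete the removed and new points at the surgery times, and apply Theorem \ref{bk}(a) with $r=r_j\to0$ slowly. This gives locally uniform convergence. Local parabolic estimates for the Ricci--DeTurck equation make it smooth, also up to $t=0$. For large $R_0$, \eqref{minp} gives $R\ge R_0-1$ outside $\phi_j(\{R\le R_0\})$ when $j$ is large. This proves the last statement.

(ii) Fix $q$. For large $j$, \eqref{deriv} shows that each point with $|\Rm|\le q$ has a two-sided parabolic neighborhood of definite size, truncated at times $0$ and $T$, which is free of surgery and has bounded curvature.

These neighborhoods are uniformly noncollapsed. To see this, follow the worldline backward until it reaches $t\le t_0$ or $t|\Rm|\ge K$. There small balls are noncollapsed, and along the way the metric on a small ball changes by a bounded factor.

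By the volume bound, a bounded number of these neighborhoods cover $\{|\Rm|\le q\}$. We apply local Hamilton compactness and diagonalize in $q$, as in \cite[Theorems 2.1 and 4.1]{KL17}. This gives a limit spacetime on which $|\Rm|$ is proper. By Proposition \ref{blow}(a), it is a singular Ricci flow.
\end{proof}

\subsection{Existence of flows with surgery}

\begin{prop}\label{exist}
Let $g_0$ generate a singular Ricci flow $\M$ on $[0,T]$. There are $K$ and a $C^\infty$-neighborhood $\mathcal U$ of $g_0$ such that every metric in $\mathcal U$ generates an $(\epsilon_0,K)$-controlled singular Ricci flow on $[0,T]$. This flow is a limit of flows with surgery with the same initial metric.
\end{prop}
\begin{proof}
Choose $K$ so that $\M$ is $(\epsilon_0/4,K-2)$-controlled.

\medskip\noindent\textbf{Claim.} There are $\mathcal U$, $\alpha_0$ and $R_0$ with the following property. Consider an $(\epsilon_0,K)$-controlled flow with surgery on $[0,T']\subset[0,T]$ which starts in $\mathcal U$. Suppose $\alpha\le\alpha_0$, and $R\ge R_0$ at all removed and new points. Then the flow is $(\epsilon_0/2,K-1)$-controlled.

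\medskip
If not, there is an admissible sequence with points $x_j$ which satisfy $t|\Rm|\ge K-1$ and are not $\epsilon_0/2$-canonical. Their times are bounded away from zero. By Proposition \ref{blow}(a), their curvatures are bounded. By Lemma \ref{conv}(i), $\phi_j^{-1}(x_j)$ subconverges to a point of $\M$ with $t|\Rm|\ge K-1$. That point is $\epsilon_0/4$-canonical, a contradiction. This proves the claim.

Shrink $\mathcal U$ so that its Ricci flows have uniformly bounded curvature on some $[0,t_0]$. Fix a metric in $\mathcal U$ and $\alpha\le\alpha_0$, and let $\Theta=\Theta(\alpha)$. Take $\varrho$ small; in particular, require $\Theta K\varrho^2\le t_0$ and $\Theta R_0\varrho^2\le1$.

Run the Ricci flow until $\max R=2\Theta\varrho^{-2}$. At that time, as long as some component contains points with $\varrho^2R\le\Theta^{-1}$ and with $\varrho^2R\ge\Theta$, perform surgery on a neck given by Proposition \ref{blow}(b). Then discard every component with $\max R\ge\Theta\varrho^{-2}$; on such a component $R\ge R_0$. Restart the flow and repeat.

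The flow remains $(\epsilon_0,K)$-controlled. During smooth evolution this follows from the claim by continuity in time, and at surgeries it follows from Lemma \ref{surg}(iii). In particular $|\Rm|$ stays bounded while $R$ does. Since $R$ is bounded below, the volume grows at most exponentially between surgeries. By Lemma \ref{surg}(ii) there are only finitely many surgeries, and hence only finitely many discarded components. So the flow is defined on $[0,T]$.

Now let $\alpha_j\to0$ and $\Theta(\alpha_j)\varrho_j^2\to0$. Lemma \ref{conv}(ii) gives a singular Ricci flow, which is $(\epsilon_0,K)$-controlled by the claim.
\end{proof}

Applying this to $g_0$ itself and using uniqueness, we see that every singular Ricci flow is a limit of flows with surgery. In particular, if $R\ge-C$ initially, then
\begin{equation}\label{vol}
\operatorname{Vol}\M_t\le e^{Ct}\operatorname{Vol}\M_0 .
\end{equation}

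\begin{proof}[Proof of Theorem \ref{open}]
Let $g_j\to g$ in $C^0$, where $g$ generates a singular Ricci flow $\M$ on $[0,T]$. By \cite{Si,BG}, the smooth Ricci flows of the $g_j$ exist on a common interval $[0,t_0]$, and $g_j(t_0)\to g(t_0)$ smoothly modulo diffeomorphisms. Proposition \ref{exist}, applied from time $t_0$, gives singular Ricci flows $\M^j$ on $[0,T]$ for large $j$.

If $\M_T=\emptyset$, we do the same on $[0,T+1]$. By Lemma \ref{conv}(i), $\inf_{\M^j_T}R\to\infty$. Hence $\M^j_{T+1}=\emptyset$ for large $j$.
\end{proof}

\section{The comparison domain}

From now on, $\bar g$ is as in Theorem \ref{main}, $T=\frac1{n-1}$, and $\bM$ is the singular Ricci flow of $\bar g$ on $[0,T]$. Unless we say otherwise, constants depend only on $n$ and $D$. By Proposition \ref{blow}(c), we may fix $K=K(n)$ so that $\bM$ is $(\epsilon_0/4,K-2)$-controlled.

\subsection{Estimates for the symmetric flow}

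For $t>0$, put
\[
y=1+\frac{\psi^2}t .
\]
The next lemma shows that the flow has hardly moved where $y$ is large.

\begin{lem}\label{back}
\
\begin{enumerate}[(i)]
\item On $\bM$ we have $R\ge-D$, $\mu\ge-D$, $\psi\le1$ and $\psi_s^2\le1+D$. The flow is extinct by time $T/2$.
\item Where $y\ge2$, we have $t|\Rm|\le Cy^{-1/4}$.
\item There is $y_0$ with the following property. Let $x\in\bM_t$ satisfy $y(x)\ge y_0$, and put $\omega=y(x)^{-1/4}$ and $\rho=\sqrt t/\omega$. Then $x$ is the center of a time-independent coordinate chart $B_{2\rho}\times[0,t]$, with $B_{2\rho}\subset\mathbb R^m$, in which
\[
|\bar g_{ij}-\delta_{ij}|\le C\omega,\qquad|\partial\bar g_{ij}|\le C\omega\,(tt')^{-1/4}\qquad\text{at each time }t'\in(0,t].
\]
\end{enumerate}
\end{lem}
\begin{proof}
(i) At an $\epsilon_0$-canonical point, the $n$ largest Ricci eigenvalues agree up to $C\epsilon_0R$, by Lemma \ref{lammu}. Hence $\lambda\le\mu+C\epsilon_0R$, and
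\begin{equation}\label{Rpsi}
R\le C\mu\le C\psi^{-2}
\end{equation}
at such a point. So $\psi\to0$ and $\mu\to\infty$ as $|\Rm|\to\infty$. The maximum principle and \eqref{sym} give $\psi^2+2(n-1)t\le1$ on $[0,T/2]$, which proves extinction.

The bound $R\ge-D$ is preserved. On each nonempty slice, $\mu$ attains its minimum. If the minimum is negative, it lies at a pole or at a point with $\psi_s\neq0$. In both cases $\lambda=\mu$ there, by \eqref{sym}, so $n(n+1)\mu=R\ge-D$. Finally, $\psi_s^2=1-\mu\psi^2\le1+D$.

(ii) By control and \eqref{Rpsi}, $t|\Rm|\le C$ where $y\ge2$. Let $q=\psi_s/\psi$, so that $q_s=-\lambda-q^2$. On a radial interval of length $c\sqrt t$, part (i) gives $|q|\le C(ty)^{-1/2}$, and Shi's estimates give $|q_{ss}|\le Ct^{-3/2}$. By interpolation, $t|q_s|\le Cy^{-1/4}$. This bounds $\lambda$, and $t|\mu|\le C/y$ by (i).

(iii) By (ii), $|t\,\partial_t\log\psi|\le Cy^{-1/4}$. For large $y_0$, it follows that a worldline with $y\ge y_0/2$ extends back to time $0$, and that $\psi$ changes along it by a factor close to $1$.

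At time $t$ use the coordinates $(s,\psi(x)\vartheta)$, where $s$ is the signed distance from the orbit of $x$ and $\vartheta$ are normal coordinates on $\Sp^n$. On $B_{2\rho}$ we have $|\partial\bar g_{ij}|\le C/\psi(x)$, and hence $|\bar g_{ij}-\delta_{ij}|\le C\omega$. Extend the coordinates along worldlines. At time $t'$ we then have $y\ge c\,y(x)t/t'$. So (ii) and Shi's estimate give
\[
|\Rm|\le C\omega t^{-1/4}t'^{-3/4},\qquad|\nabla\Rm|\le C\omega t^{-1/4}t'^{-5/4}.
\]
Integrating the evolution of the metric and of the Christoffel symbols from $t'$ to $t$ proves the claim.
\end{proof}

\subsection{Comparison maps}

On any flow, put $P=t\big(R+n(n+1)D\big)$. For a large constant $A$, to be fixed in Section 6.1, the \emph{comparison domain} is the compact set
\[
\X=\{P\le3A\}\subset\bM .
\]
It contains $\bM_0$ and the charts of Lemma \ref{back}(iii). For $x\in\bM_t$ with $y(x)\ge y_0$, let $\mathcal P(x)=B(x,\sqrt t)\times[0,t]$. Let $k_0=[4/\epsilon_0]+4$. For a symmetric two-tensor $k$ and a spatial vector field $V$ on $\X$, define
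\[
\|(k,V)\|=\sup_\X\Big(\sum_{i=0}^{k_0}t^{i/2}|\nabla^ik|+\sqrt t\,|V|\Big)+\sup_{y(x)\ge y_0}\Big(t(x)^{-m/2}\iint_{\mathcal P(x)}|\nabla k|^2+|V|^2\Big)^{1/2}.
\]
The second term is a Carleson norm of the kind used in \cite{KoL}.

\begin{defin}
Let $\M$ be a singular Ricci flow on $[0,T]$ starting on $\Sp^{n+1}$. A \emph{comparison map} is a time-preserving embedding $\Phi$ of a neighborhood of $\X$ into $\M$ which is the identity at $t=0$. We write
\[
\|\Phi\|=\|(\Phi^*g-\bar g,\ \Phi^*\partial_t-\partial_t)\| .
\]
\end{defin}

If $\|\Phi\|$ is small, then any tensor $k$ and spatial vector field $V$ on $\Phi(\X)$ satisfy
\begin{equation}\label{crude}
\|(\Phi^*k,\Phi^*V)\|\le C\big(\|k\|_{C^{k_0}(\Phi(\X))}+\|V\|_{C^0(\Phi(\X))}\big).
\end{equation}
This follows by expressing the difference of the two connections through $\nabla(\Phi^*g-\bar g)$.

\begin{lem}\label{control}
If $A$ is large and $\|\Phi\|$ is small depending on $A$, then $tR\ge2A$ on $\M\setminus\Phi(\X)$, and $\M$ is $(\epsilon_0,K)$-controlled.
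\end{lem}
\begin{proof}
The set $Y=\M\setminus\Phi(\X)$ contains no points of small time, and $tR\ge2A$ on $\partial Y$. By \eqref{minp}, $R>0$ on $Y$. Then $\Box(tR)>0$ on $Y$, and the minimum principle gives the first statement.

Let $L=L(\epsilon_0/2)$. For large $A$, a point of $\M$ with $K-1\le t|\Rm|\le LK$ is the image of an $\epsilon_0/4$-canonical point whose canonical neighborhood lies in $\X$. It is therefore $\epsilon_0/2$-canonical. Together with Proposition \ref{blow}(a), this shows that $(\epsilon_0,K)$-control on $[0,t]$ implies $(\epsilon_0/2,K-1)$-control on $[0,t]$. The points which are not $\epsilon_0$-canonical lie in a compact set, so the second statement follows by continuity in $t$.
\end{proof}

\section{A maximum principle for the linearized flow}

Let $\Lambda$ be the largest eigenvalue of $h_{ij}\mapsto R_{ikjl}h_{kl}$ on symmetric two-tensors, and put
\[
\Dop=t(\Box-2\Lambda).
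\]
A solution of the Lichnerowicz heat equation satisfies $\Dop|h|\le0$ wherever $h\ne0$.

\subsection{The barrier}

Part (i) of the next lemma is the Anderson--Chow inequality; see \cite{AC,CW} and \cite[Section 6]{BHZ}. We include the proof because we need its equality case.

\begin{lem}\label{ac}
\
\begin{enumerate}[(i)]
\item If $\mu\sC_v+\lambda\sE_v$ has $\mu\ge0$ and $R>0$, then $|\Ric|^2\ge\Lambda R$. Equality holds only if $\lambda=0$ or $\lambda=\mu$.
\item There are $\sigma,\epsilon_1,c>0$, depending only on $n$, such that $(\Box-2\Lambda)R^{1+\sigma}\ge cR^{2+\sigma}$ at every $\epsilon_1$-canonical point of any Ricci flow.
\end{enumerate}
\end{lem}
\begin{proof}
(i) The eigenvalues are $-\mu$, $-\lambda$, and the two roots of $\xi^2-(n-1)\mu\xi-n\lambda^2$. The larger root is at least $\sqrt n|\lambda|$, so it equals $\Lambda$. The number
\[
\xi=\frac{|\Ric|^2}R=(n-1)\mu+\frac{n(n+1)\lambda^2}R
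\]
is positive and satisfies
\[
\xi^2-(n-1)\mu\xi-n\lambda^2=n\lambda^2\Big(\frac{(n+1)|\Ric|^2}{R^2}-1\Big)\ge0 .
\]
Hence $\xi\ge\Lambda$, and equality forces $\lambda=0$ or the Einstein condition $\lambda=\mu$.

(ii) Where $R=1$,
\[
(\Box-2\Lambda)R^{1+\sigma}=2(|\Ric|^2-\Lambda)+\sigma\big(2|\Ric|^2-(1+\sigma)|\nabla R|^2\big).
\]
On $\mathcal K$ the first term is nonnegative. We claim that $\nabla R=0$ where it vanishes. If $\lambda=0$, the model is the cylinder. If $\lambda=\mu$, then $\nabla\mu=0$ by \eqref{sym}, or by symmetry at a pole, and $\nabla(\mu-\lambda)=0$ by Lemma \ref{lammu}. This proves the claim.

By compactness, the expression is positive on $\mathcal K$ for small $\sigma$. It depends continuously on $\Rm$ and $\nabla\Rm$, so (ii) follows.
\end{proof}

Let $b=\frac1{8(1+D)}$ and $w=1+y^{-b}$. Fix a cutoff $\chi$ with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. For constants $\beta,H>0$, define
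\begin{equation}\label{u}
W=\chi(tR)\,w+\big(1-\chi(tR)\big)(tR)^{1+\sigma},\qquad u=e^{Ht}(P+\beta W).
\end{equation}

\begin{lem}\label{barrier}
The constants $\beta$ and $H$ can be chosen so that $u\ge\beta$ and $\Dop u\ge cy^{-b}$ on $\bM$ for $t>0$.
\end{lem}
\begin{proof}
We have $P\ge0$ and $W\ge1$, so $u\ge\beta$. By \eqref{sym},
\[
t\,\Box y=-(y-1)-2(n-1)-4\psi_s^2,\qquad t|\nabla y|^2=4\psi_s^2(y-1).
\]
Therefore
\begin{equation}\label{w}
t\,\Box w\ge by^{-b-1}\big(y+2n-3-4b\psi_s^2\big)\ge by^{-b},\qquad \sqrt t\,|\nabla w|\le C .
\end{equation}

Using Proposition \ref{blow}(c), choose $K_1$ so that points with $t|\Rm|\ge K_1$ are $\min\{\epsilon_0,\epsilon_1\}$-canonical and have $tR\geq3$. On this set, Lemma \ref{ac} gives $\Dop W>0$ and $\Dop P\ge tR-CtP$.

On the set $t|\Rm|\le K_1$, consider the tensor $S=t(\Rm+D\sI)$. By Lemma \ref{back}(i), it has $\mu_S\ge0$ and $R_S=P\ge0$. We have
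\[
\Dop P=J(S)+O(t),\qquad J(S):=R_S+2\big(|\Ric_S|^2-\Lambda_SR_S\big).
\]
By Lemma \ref{ac}(i), $J(S)>0$ unless $S=0$. We split this set in two, using a small constant $\gamma$.

Where $t|\Rm|\le\gamma$, we have $W=w$. Lemma \ref{back}(ii) gives $t|\Rm|\le C\gamma^{1/2}y^{-1/8}$ there. Since $b\le\frac18$, \eqref{w} allows us to fix $\gamma$ so that $\Dop W\ge\frac b2y^{-b}$. In this region $\Dop P\ge-Ct$.

Where $\gamma\le t|\Rm|\le K_1$, the positivity of $J$ gives $\Dop P\ge c-Ct$. Shi's estimates and \eqref{w} give $\Dop W\ge-C$.

For small $\beta$ we conclude that $\Dop(P+\beta W)\ge cy^{-b}-Ct(1+P)$ everywhere. For large $H$, the derivative of $e^{Ht}$ absorbs the last term.
\end{proof}

Now let $\Phi$ be a comparison map into $\M$. Define $u$ on $\M$ by \eqref{u}, using the scalar curvature of $\M$ and the function $w\circ\Phi^{-1}$. This makes sense because $\{tR\le2\}\subset\Phi(\X)$ by Lemma \ref{control}.

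Fix $A\ge m$ large. By Lemma \ref{control} and Proposition \ref{blow}(a), the points outside $\Phi(\X)$ are $\epsilon_1$-canonical. There Lemma \ref{ac}(ii) gives
\[
e^{-Ht}\Dop u\ge c\beta(tR)^{2+\sigma}-C(tR)^2>0 .
\]
On $\X$ we have $t|\nabla^2y|\le C(1+\psi^2|\lambda|)\le Cy$, and so $t|\nabla^2w|\le C$. It follows that the values of $u$ and $\Dop u$ at $x\in\X$ and at $\Phi(x)$ differ by at most $C\|\Phi\|$.

We have shown the following. Given any $y_1$, if $\|\Phi\|$ is small depending on $y_1$, then for $t>0$
\begin{equation}\label{super}
c\,(1+t|\Rm|)^{1+\sigma}\le u\le C(1+t|\Rm|)^{1+\sigma}\ \text{ on }\M,\qquad \Dop u>0\ \text{ outside }\Phi(\{y\ge y_1\}).
\end{equation}
The constants $c,C$ do not depend on $y_1$.

\subsection{The linear estimate}

\begin{prop}\label{linear}
There are $\delta_1,C>0$ with the following property. Let $\Phi$ be a comparison map into $\M$ with $\|\Phi\|\le\delta_1$. Let $h$ be a smooth solution of $\partial_th=\Delta_Lh$ on $\M$ which is bounded by a polynomial in $|\Rm|$. Then
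\[
|h|\le C(1+t|\Rm|)^{1+\sigma}\sup_{\M_0}|h| .
\]
Moreover, if $V$ is a spatial vector field with $|V|\le|\nabla h|$, then $\|(\Phi^*h,\Phi^*V)\|\le C\sup_{\M_0}|h|$.
\end{prop}
\begin{proof}
\textbf{Step 1: The growth at high curvature.} Let $e=1+\sigma/2$ and $\nu=1+|\Rm|$. We first show that $|h|/\nu^e$ is bounded, by a constant which may depend on $h$ and $\M$.

Choose $e'>e$ with $|h|=o(\nu^{e'})$. For each $\gamma>0$, the function $|h|/(\nu^e+\gamma\nu^{e'})$ attains its maximum at some point $x_\gamma$. If these maxima are unbounded as $\gamma\to0$, then $\nu(x_\gamma)\to\infty$. By the proof of Proposition \ref{blow}(a), the rescalings at $x_\gamma$ subconverge to a model on $(-\infty,0]$. Normalize $h$ to have norm $1$ at $x_\gamma$. It then subconverges to a nonzero solution on the model, bounded by $C\max\{R^e,R^{e'}\}\le C'R^e$. This contradicts Theorem \ref{bk}(b).

\medskip\noindent\textbf{Step 2: The maximum principle.} By Step 1 and \eqref{super}, $N=\sup_{t>0}|h|/u$ is finite, and $|h|/u\to0$ as $|\Rm|\to\infty$. A positive maximum of $|h|/u$ on $\{t\ge t'\}$ can occur only at time $t'$ or at a point where $\Dop u\le0$. Letting $t'\searrow0$, we obtain
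\begin{equation}\label{N}
N\le C\sup_{\M_0}|h|+C\sup_{\Phi(\{y\ge y_1\})}|h| .
\end{equation}
Interior estimates on parabolic neighborhoods of radius $c\sqrt t$ give
\begin{equation}\label{int}
t^{i/2}|\nabla^ih|\le CN\quad\text{on }\Phi(\X),\qquad 0\le i\le k_0 .
\end{equation}

\medskip\noindent\textbf{Step 3: The region where $y$ is large.} Let $x\in\bM_t$ satisfy $y(x)\ge y_0$. Pull $g$ and $h$ back by $\Phi$ to the chart of Lemma \ref{back}(iii). Put
\[
\theta=\omega+\|\Phi\|,\qquad G=|\partial g|+|\Phi^*\partial_t-\partial_t| .
\]
Let $\mathcal Q$ denote any cylinder $B_{2\sqrt t}(z)\times[0,t]$ with $z\in B_{3\rho/2}$. By Lemma \ref{back}(iii) and the definition of $\|\Phi\|$,
\begin{equation}\label{coef}
|g_{ij}-\delta_{ij}|+\sqrt{t'}\,G\le C\theta,\qquad\iint_{\mathcal Q}G^2\le C\theta^2t^{m/2}.
\end{equation}
For the integral, we use the pointwise bound when $t'\ge t/4$, and cover the rest of $\mathcal Q$ by boundedly many sets $\mathcal P(x')$ with $x'\in\bM_{t/4}$.

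In coordinates, the terms of the equation which involve $\partial^2g$ or derivatives of $\Phi^*\partial_t$ contain no derivative of $h$. By the product rule, the equation can therefore be written as
\[
\partial_th-\Delta_{\mathbb R^m}h=\operatorname{div}f_1+f_0,
\]
\[
|f_1|\le C(\theta|\partial h|+G|h|),\qquad|f_0|\le C(G|\partial h|+G^2|h|).
\]
We may assume that $y_0$ is large and $\delta_1$ is small, so that $\theta$ is small. Multiply the equation by $\zeta^2h$, where $\zeta$ is a spatial cutoff at scale $\sqrt t$, and integrate. Using $|h|\le CN$, \eqref{coef} and Young's inequality, we find for $z\in B_\rho$ that
\begin{equation}\label{energy}
\iint_{\mathcal Q}|\partial h|^2\le CN^2t^{m/2}.
\end{equation}
Together with \eqref{int} and \eqref{coef}, this gives
\begin{equation}\label{source}
|f_1|\le\frac{C\theta N}{\sqrt{t'}},\qquad|f_0|\le\frac{C\theta N}{t'},\qquad\iint_{\mathcal Q}|f_0|\le C\theta Nt^{m/2}.
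\end{equation}

Now let $\zeta$ be a cutoff at scale $\rho$, supported in $B_\rho$ and equal to $1$ at the origin. Then $\zeta h$ solves an equation of the same form on $\mathbb R^m$, with sources
\[
\zeta f_1-2h\,\partial\zeta\qquad\text{and}\qquad\zeta f_0-f_1\cdot\partial\zeta+h\,\Delta_{\mathbb R^m}\zeta .
\]
Since $\rho=\sqrt t/\omega$, these also satisfy \eqref{source}.

Apply Duhamel's formula at $x$. The divergence term contributes at most
\[
C\theta N\int_0^t(t-t')^{-1/2}t'^{-1/2}\,dt'\le C\theta N .
\]
For the other source, use the pointwise bound when $t'\ge t/2$. When $t'\le t/2$, the heat kernel is at most $Ct^{-m/2}e^{-|z|^2/4t}$, and we sum the integral bound over a lattice of cylinders $\mathcal Q$. The result is
\[
|h|(\Phi(x))\le C\sup_{\M_0}|h|+C\big(y(x)^{-1/4}+\|\Phi\|\big)N .
\]

\medskip\noindent\textbf{Step 4: Conclusion.} The constants in this inequality and in \eqref{N} do not depend on $y_1$. Choose $y_1\ge y_0$ large and then $\delta_1$ small. We can then absorb the last term, and obtain $N\le C\sup_{\M_0}|h|$. This is the first assertion. The second follows from \eqref{int}, \eqref{coef} and \eqref{energy}.
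\end{proof}

\section{Construction of comparison maps}

Let $g$ be a smooth metric with $\eta':=\sup|g-\bar g|_{\bar g}$ small, and set
\[
g_0^r=\bar g+r(g-\bar g),\qquad r\in[0,1].
\]
Let $I$ be the set of $r$ for which $g_0^r$ generates a singular Ricci flow $\M^r$ on $[0,T]$. It is open by Proposition \ref{exist}. For $r\in I$, let $d(r)\in[0,\infty]$ be the infimum of $\|\Phi\|$ over all comparison maps into $\M^r$. Then $0\in I$ and $d(0)=0$.

\begin{lem}\label{dini}
There is $C_*=C_*(n,D)$ such that, if $r\in I$ and $d(r)<\delta_1$, then
\[
\limsup_{r'\searrow r}\frac{d(r')-d(r)}{r'-r}\le C_*\eta' .
\]
\end{lem}
\begin{proof}
Let $r_j\searrow r$. By Proposition \ref{exist}, the flows $\M^{r_j}$ form an admissible sequence. Apply Theorem \ref{bk}(a) with the parameter $(r_j-r)^{1/(2E)}$. We obtain embeddings $\phi_j$ into $\M^{r_j}$, defined on sets which exhaust $\M^r$, such that $h_j=\phi_j^*g^{r_j}-g^r$ satisfies
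\[
|h_j|\le C'(r_j-r)(1+|\Rm|)^E .
\]
The constant $C'$ depends on $\M^r$, but not on $j$. Put $V_j=\phi_j^*\partial_t-\partial_t$.

The tensors $h_j$ solve the Ricci--DeTurck equation with initial values $(r_j-r)(g-\bar g)$. By local parabolic estimates, a subsequence satisfies
\[
\frac{h_j}{r_j-r}\to h,\qquad\frac{V_j}{r_j-r}\to V
\]
smoothly on compact subsets of $\M^r$. The limit $h$ solves the Lichnerowicz heat equation, has initial value $g-\bar g$, and is bounded by a polynomial in $|\Rm|$. Also $|V|\le C(n)|\nabla h|$.

Let $\Phi$ be a comparison map into $\M^r$ with $\|\Phi\|\le\delta_1$. Then $\Phi(\X)$ lies in a compact set which does not depend on $\Phi$. For large $j$, the composition $\phi_j\circ\Phi$ is a comparison map into $\M^{r_j}$. By Proposition \ref{linear} and \eqref{crude},
\[
\|\phi_j\circ\Phi\|\le\|\Phi\|+\|(\Phi^*h_j,\Phi^*V_j)\|\le\|\Phi\|+(r_j-r)\big(C_*\eta'+o(1)\big).
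\]
Here $C_*$ does not depend on $C'$, and the term $o(1)$ is uniform in $\Phi$. Taking the infimum over $\Phi$ proves the lemma.
\end{proof}

\begin{lem}\label{closed}
If $r_j\in I$, $r_j\to r$ and $d(r_j)\le\delta_1/2$, then $r\in I$ and $d(r)\le\liminf d(r_j)$.
\end{lem}
\begin{proof}
By Lemma \ref{control}, the flows $\M^{r_j}$ form an admissible sequence. Their volumes are bounded by \eqref{vol}. So $r\in I$ by Lemma \ref{conv}(ii).

Choose comparison maps $\Phi_j$ with $\|\Phi_j\|\le d(r_j)+o(1)$, and let $\phi_j$ be given by Lemma \ref{conv}(i). The curvature on $\Phi_j(\X)$ is bounded independently of $j$. Hence these sets lie in the $\phi_j$-images of a fixed compact subset of $\M^r$. Then $\phi_j^{-1}\circ\Phi_j$ is a comparison map into $\M^r$, and \eqref{crude} gives $\|\phi_j^{-1}\circ\Phi_j\|\le\|\Phi_j\|+o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Choose a small $\eta=\eta(n,D)$ with $2C_*\eta\le\delta_1/2$, and suppose $\eta'\le\eta$. We claim that $1\in I$ and
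\begin{equation}\label{lip}
d(1)\le2C_*\sup|g-\bar g|_{\bar g}.
\end{equation}
This is clear if $\eta'=0$. Otherwise consider the set $\{r\in I: d(r)\le2C_*\eta'r\}$. It contains $0$ and is closed by Lemma \ref{closed}. By Lemma \ref{dini}, its maximum cannot be less than $1$. This proves the claim.

Thus $g$ generates a singular Ricci flow $\M$ on $[0,T]$, and there is a comparison map with $\|\Phi\|\le\delta_1$. The flow is unique by \cite{BK,Has}, and it is a limit of flows with surgery by Proposition \ref{exist}. By Lemma \ref{control} and Proposition \ref{blow}(a), it is $(\epsilon,L(\epsilon)K)$-controlled for every $\epsilon>0$.

At points with $t|\Rm|\ge K$, noncollapsing follows from Lemma \ref{basic}(i). Every other point is the center of a ball of radius $c\sqrt t$ which is the image under $\Phi$ of a region of $\bM$ with $t|\Rm|\le C$. Theorem \ref{bhz} then gives noncollapsing below the scale $\sqrt t$.

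Finally, $\bM_{T/2}=\emptyset$, so Lemma \ref{control} gives $R\ge4A/T$ on $\M_{T/2}$. Since $A\ge m$, the flow is extinct by time $T=\frac1{n-1}$.
\end{proof}

The constant $A$ can be taken as large as we like, at the cost of changing $\eta$ and $C_*$. Inequality \eqref{lip} is therefore also a stability estimate. On each region $\{tR\le A\}$ of the symmetric flow, the two flows differ by at most $C(n,D,A)\sup|g-\bar g|_{\bar g}$, through all singular times, provided this supremum is small in terms of $n$, $D$ and $A$.

\begin{thebibliography}{99}
\bibitem{AC} G. Anderson and B. Chow, \emph{A pinching estimate for solutions of the linearized Ricci flow system on 3-manifolds}, Calc. Var. Partial Differential Equations 23 (2005).
\bibitem{ACK} S. Angenent, M. C. Caputo and D. Knopf, \emph{Minimally invasive surgery for Ricci flow singularities}, J. Reine Angew. Math. 672 (2012).
\bibitem{AK} S. Angenent and D. Knopf, \emph{An example of neckpinching for Ricci flow on $S^{n+1}$}, Math. Res. Lett. 11 (2004).
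\bibitem{BCW} R. Bamler, E. Cabezas-Rivas and B. Wilking, \emph{The Ricci flow under almost non-negative curvature conditions}, Invent. Math. 217 (2019).
\bibitem{BK} R. Bamler and B. Kleiner, \emph{Uniqueness and stability of Ricci flow through singularities}, Acta Math. 228 (2022); arXiv:1709.04122.
\bibitem{BL} R. Bamler and Y. Lai, \emph{Cylindrical Ricci flows and the PDE--ODI principle}, arXiv:2611.29246.
\bibitem{B3MP} L. Bessi\`eres, G. Besson, M. Boileau, S. Maillot and J. Porti, \emph{Geometrisation of 3-manifolds}, European Mathematical Society, 2010.
\bibitem{Br} S. Brendle, \emph{Ricci flow with surgery on manifolds with positive isotropic curvature}, Ann. of Math. 190 (2019).
\bibitem{BDNS} S. Brendle, P. Daskalopoulos, K. Naff and N. Sesum, \emph{Uniqueness of compact ancient solutions to the higher dimensional Ricci flow}, J. Reine Angew. Math. 795 (2023).
\bibitem{BN} S. Brendle and K. Naff, \emph{Rotational symmetry of ancient solutions to the Ricci flow in higher dimensions}, Geom. Topol. 27 (2023).
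\bibitem{BT} S. Brendle and R. Tsiamis, \emph{Ricci flow on manifolds with positive isotropic curvature in all dimensions}, arXiv:2610.02325.
\bibitem{BG} P. Burkhardt-Guim, \emph{Pointwise lower scalar curvature bounds for $C^0$ metrics via regularizing Ricci flow}, Geom. Funct. Anal. 29 (2019).
\bibitem{BHZ} T. Buttsworth, M. Hallgren and Y. Zhang, \emph{Canonical surgeries in rotationally invariant Ricci flow}, arXiv:2201.09387.
\bibitem{Ca} T. Carson, \emph{Ricci flow from some spaces with asymptotically cylindrical singularities}, preprint, 2018.
\bibitem{CZ1} B.-L. Chen and X.-P. Zhu, \emph{Ricci flow with surgery on four-manifolds with positive isotropic curvature}, J. Differential Geom. 74 (2006).
\bibitem{CZ2} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. 74 (2006).
\bibitem{CW} J.-B. Chen and J.-Y. Wu, \emph{Pinching estimates for solutions of the linearized Ricci flow system in higher dimensions}, Differential Geom. Appl. 46 (2016).
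\bibitem{Ha} R. Hamilton, \emph{Four-manifolds with positive isotropic curvature}, Comm. Anal. Geom. 5 (1997).
\bibitem{Has} R. Haslhofer, \emph{Uniqueness and stability of singular Ricci flows in higher dimensions}, Proc. Amer. Math. Soc. 150 (2022); arXiv:2110.03412.
\bibitem{IKS} J. Isenberg, D. Knopf and N. Sesum, \emph{Ricci flow neckpinches without rotational symmetry}, arXiv:1312.2933.
\bibitem{KL08} B. Kleiner and J. Lott, \emph{Notes on Perelman's papers}, Geom. Topol. 12 (2008).
\bibitem{KL17} B. Kleiner and J. Lott, \emph{Singular Ricci flows I}, Acta Math. 219 (2017).
\bibitem{KoL} H. Koch and T. Lamm, \emph{Geometric flows with rough initial data}, Asian J. Math. 16 (2012).
\bibitem{LZ} X. Li and Y. Zhang, \emph{Ancient solutions to the Ricci flow in higher dimensions}, Comm. Anal. Geom. 30 (2022).
\bibitem{P1} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
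\bibitem{P2} G. Perelman, \emph{Ricci flow with surgery on three-manifolds}, arXiv:math/0303109.
\bibitem{SS} F. Schulze and N. Sesum, \emph{Stability of neckpinch singularities}, preprint, 2020.
\bibitem{Si} M. Simon, \emph{Deformation of $C^0$ Riemannian metrics in the direction of their Ricci curvature}, Comm. Anal. Geom. 10 (2002).
\end{thebibliography}

\end{document}
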